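\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\cO{{\mathcal O}}
\def\R{{\mathbb R}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{On hyperbolic rank rigidity without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Riemannian manifold of finite volume, with sectional curvatures in $[-1,0]$ and higher hyperbolic rank, is locally symmetric. The upper curvature bound can be replaced by the absence of focal points or, for closed manifolds, by the Anosov property. In odd dimensions the absence of conjugate points suffices. This removes the $\frac14$-pinching from a theorem of Connell--Nguyen--Spatzier, and the restrictions on dimension and pinching from a theorem of Constantine.
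\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Throughout, $M$ is a connected complete $C^\infty$ Riemannian manifold of dimension $n\geq2$ with sectional curvature $K\geq-1$. We write $\varphi_t$ for the geodesic flow on the unit tangent bundle $SM$, and $\gamma_v$ for the geodesic with initial vector $v$.

\begin{definition}
$M$ has \emph{higher hyperbolic rank} if every geodesic $\gamma$ carries a nonzero perpendicular Jacobi field $J$ such that $K(\gamma',J)=-1$ wherever $J\neq0$.
\end{definition}

The quotients of the real, complex and quaternionic hyperbolic spaces and of the Cayley plane have this property, once the minimum of the curvature is normalized to $-1$. Connell, Nguyen and Spatzier \cite{CNS20,CNS22} conjectured that there are no other closed examples. We prove this in nonpositive curvature, and we allow finite volume.

\begin{theorem}\label{th:1}
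If $M$ has finite volume, $-1\leq K\leq0$, and higher hyperbolic rank, then $M$ is a locally symmetric space of negative curvature.
\end{theorem}

Some positive curvature can be allowed. To state the general result we count parallel fields.

\begin{definition}
For $v\in SM$, let $H(v)\subset v^\perp$ be the space of vectors $w$ whose parallel translate $w(t)$ along $\gamma_v$ satisfies $R(w(t),\gamma_v')\gamma_v'=-w(t)$ for all $t\in\R$. Let $k=\min_{v\in SM}\dim H(v)$.
\end{definition}

\begin{theorem}\label{th:2}
Let $M$ have finite volume, $K\geq-1$, no conjugate points, and higher hyperbolic rank. Then $M$ is a locally symmetric space of negative curvature in each of the following cases:
\begin{enumerate}
\item $M$ has no focal points;
\item $M$ is closed and $\varphi_t$ is Anosov;
\item $n$ is odd;
\item $k\geq2$.
\end{enumerate}
\end{theorem}

Theorem \ref{th:1} is contained in case (1). There is also a purely dynamical formulation.

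\begin{corollary}\label{cor}
Let $M$ have finite volume and $-1\leq K\leq0$. Suppose that for some $\varphi_t$-invariant probability $\mu$ of full support, the largest Lyapunov exponent equals $1$ at $\mu$-almost every vector. Then $M$ is a locally symmetric space of negative curvature.
\end{corollary}

\begin{remark}
The conjecture as originally stated assumes only $K\geq-1$, and we do not prove it in that generality. We say nothing about manifolds with conjugate points. Among manifolds without conjugate points, one case is left: $n$ is even, $k=1$, there are focal points, and the flow is not Anosov.
\end{remark}

The model for such results is the Euclidean rank rigidity theorem of Ballmann \cite{Ba85} and Burns--Spatzier \cite{BS87}. Hamenst\"adt \cite{Ha91} introduced the hyperbolic rank and proved rigidity for closed manifolds with $K\leq-1$. The spherical analogue is due to Shankar, Spatzier and Wilking \cite{SSW05}. In these theorems the distinguished curvature is the upper bound.

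Less was known when it is the lower bound. Constantine \cite{Co08} used frame flows to treat closed nonpositively curved manifolds of Euclidean rank one which are odd dimensional or strongly pinched. In these cases the curvature is constant. Lin \cite{Li18} settled dimension three, in finite volume and with no curvature assumption. The closest result to ours is \cite{CNS20}, which proves Theorem \ref{th:1}, and a version of Corollary \ref{cor}, for closed manifolds with $-1\leq K\leq-\frac14$. Metrics close to a locally symmetric one are studied in \cite{CNS22}. To our knowledge the general even dimensional case was open even for closed manifolds of negative curvature. The present argument needs neither pinching, nor compactness, nor ergodicity of the geodesic flow.

\subsection{Ideas of the proofs}

Our first idea resembles one of Saghin \cite{Sa23}. He transports the center bundle of a partially hyperbolic map along the strong leaves, and corrects the transport by a projection onto the center. The estimates then involve only the ratio $\lambda_c^+/(\lambda_c^-\lambda_u^\theta)$ between the center rates and the strong rate, and no pinching condition is needed.

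In our problem the Jacobi fields $e^{\pm t}w(t)$, $w\in H(v)$, play the role of the strong bundles, and the remaining perpendicular Jacobi fields form the center. The bound $K\geq-1$ makes this center $\theta$-bunched on average with $\theta=2$. The theorems of \cite{Sa23} require $\theta\leq1$. We differentiate the symplectic form along the strong directions and obtain two operators $P^+$ and $P^-$ on the center. Bunching forces their squares to vanish. That invariant tensors vanish when exponents do not match is a familiar principle from \cite{Ka88,BFL92}, and it is also used in \cite{CNS20}.

The second idea is that $P^++P^-$ is invertible. The spaces $\R v\oplus H(v)$ cut out a local fibration of each tangent sphere by great spheres (compare \cite{SSS16}), and a trace identity along its fibers determines the eigenvalues of $P^++P^-$. It follows that the kernels of $P^\pm$ are the stable and unstable parts of the center, which are therefore smooth.

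It remains to show that the center rates are exactly $\pm\frac12$. For $k\geq2$ this is linear algebra. For $k=1$ a curvature inequality shows that the fibration is defined on the whole sphere, and we conclude by computing its Euler number. See \cite{GG01} for a related rigidity theorem on $S^3$.

\subsection{Several applications}

Let $M$ have finite volume and $-1\leq K\leq0$. Each of the following conditions implies that $M$ is locally symmetric.
\begin{enumerate}
\item Every geodesic lies in an immersed totally geodesic surface of curvature $-1$. This is a special case of Theorem \ref{th:1}.
\item The largest Lyapunov exponent equals $1$ almost everywhere for the Liouville measure. Thus only symmetric spaces attain the bound given by the minimum of the curvature.
\item The closed orbits with largest exponent $1$ are dense in $SM$. Apply Corollary \ref{cor} to a countable convex combination of the corresponding periodic measures.
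\end{enumerate}

\subsection{Organization of the paper}

Section 2 collects the facts we need about Jacobi fields, proves the bunching estimate and defines $P^\pm$. The theorems and the corollary are proved in Section 3.

\section{Preparations}

From now on $M$ has finite volume and no conjugate points.

\subsection{Jacobi fields and Green tensors.}

For $v\in SM$ define symmetric operators on $v^\perp$ by
$$R_v=R(\cdot,v)v,\qquad S_v=R_v+I\geq0.$$
A prime denotes the covariant derivative along a geodesic, and a star denotes the adjoint. If $a$ is a tangent vector at the foot point of $v$, then $a(t)$ is its parallel translate along $\gamma_v$.

We write $\xi\in T_vSM$ as $(\xi_1,\xi_2)$, with horizontal part $\xi_1$ and vertical part $\xi_2\perp v$. Then $D\varphi_t\xi=(J(t),J'(t))$, where $J$ is the Jacobi field with initial data $\xi$. The flow preserves the closed form
$$\omega(\xi,\eta)=\la\xi_2,\eta_1\ra-\la\eta_2,\xi_1\ra.$$
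We call $v$ \emph{recurrent} if it is recurrent in both time directions. Recurrent vectors have full measure for every invariant probability, and they are dense because the volume is finite.

For $a\perp v$, let $J_T$ be the Jacobi field with $J_T(0)=a$ and $J_T(T)=0$. The \emph{Green tensors} are defined by $U^\pm(v)a=\lim_{T\to\mp\infty}J_T'(0)$. We use the following classical facts \cite{Eb73,Es77,Kl74}.
\begin{enumerate}
\item[(G1)] The limits exist, are symmetric and measurable, and satisfy $-I\leq U^-\leq U^+\leq I$. Along each orbit they solve $U'+U^2+R=0$.
\item[(G2)] A perpendicular Jacobi field which is bounded for $t\geq0$ satisfies $J'=U^-J$. If it is bounded for $t\leq0$, then $J'=U^+J$.
\item[(G3)] If $K\leq0$, there are no focal points. If there are no focal points, then there are no conjugate points and $U^-\leq0\leq U^+$.
\item[(G4)] If $M$ is closed and $\varphi_t$ is Anosov, then there are no conjugate points, $U^\pm$ are continuous, and $U^+-U^-\geq cI$ for some $c>0$.
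\end{enumerate}
The Riccati equation says that $Y=I-U^+\geq0$ satisfies
\begin{equation}\label{eq:Y}
Y'=S-2Y+Y^2.
\end{equation}
Since $U^-(v)=-U^+(-v)$, each statement about $I-U^+$ has a time-reversed version for $I+U^-$.

\subsection{The strong directions and the center.}

Let
$$V(v)=\R v\oplus H(v),\qquad N(v)=V(v)^\perp,\qquad \cO=\{v\in SM:\ \dim H(v)=k\}.$$
Both $H$ and $N$ are parallel along geodesics and invariant under $R_v$. Hence the Jacobi equation splits, $U^\pm$ preserve $N$, and $U^\pm=\pm I$ on $H$. The spaces
$$E^\pm=\{(w,\pm w):\ w\in H\},\qquad E^c=\{(a,b):\ a,b\in N\}$$
are $D\varphi_t$-invariant, and $D\varphi_t(w,\pm w)=e^{\pm t}(w(t),\pm w(t))$. Together with the flow direction they span $TSM$.

The next two lemmas adapt observations of \cite{CNS20} to our setting.

\begin{lemma}\label{le:H}
The function $\dim H$ is upper semicontinuous, the set $\cO$ is open and invariant, and $H$ is a smooth bundle over $\cO$. If $M$ has higher hyperbolic rank, then $k\geq1$.
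\end{lemma}

\begin{proof}
If $v_j\to v$, every limit of vectors in $H(v_j)$ lies in $H(v)$. This gives the semicontinuity, so $\cO$ is open. It is clearly invariant.

Let $v\in\cO$. For large $T$, the space $H(v)$ is the kernel of the nonnegative form $a\mapsto\int_{-T}^T\la Sa(t),a(t)\ra\,dt$. At a nearby vector $\tilde v$, the kernel of the corresponding form has dimension at most $k$ and contains $H(\tilde v)$. So it equals $H(\tilde v)$, and it varies smoothly.

Now let $v$ be recurrent, and let $J$ be a Jacobi field along $\gamma_v$ as in the definition of higher hyperbolic rank. Since $S\geq0$, we have $SJ=0$, and so $J''=J$. Therefore $J/|J|$ is asymptotic, as $t\to+\infty$, to a parallel unit field $a(t)$. Choose $t_j\to+\infty$ with $\varphi_{t_j}v\to v$ and $a(t_j)\to w$. Passing to the limit in $S(J/|J|)(t_j+t)=0$ gives $w\in H(v)$. Thus $H\neq0$ on a dense set, and by semicontinuity everywhere.
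\end{proof}

The following estimate is the bunching of the center. It does not use the rank hypothesis.

\begin{lemma}\label{le:bunch}
Let $\mu$ be an invariant probability. For $\mu$-almost every $v$ there are $\rho<1$ and $L>0$ such that
$$\big\|\big(D\varphi_t|_{E^c(v)}\big)^{\pm1}\big\|\leq Le^{\rho|t|}\qquad\hbox{for all }t\in\R.$$
\end{lemma}

\begin{proof}
Let $v$ be recurrent, and let $H^-(v)\supset H(v)$ be the space of $a\perp v$ with $Sa(t)=0$ for all $t\leq0$. Translate $H^-(v)$ to $\varphi_{-t_j}v$, where $t_j\to+\infty$ and $\varphi_{-t_j}v\to v$. Any limit of these spaces lies in $H(v)$. Hence $H^-(v)=H(v)$.

Suppose that $U^+(v)a=a$, and let $f(t)=\la Ya(t),a(t)\ra\geq0$. By \eqref{eq:Y},
$$f'\geq\la Sa,a\ra-2f.$$
So $e^{2t}f$ is nondecreasing and vanishes at $0$. It follows that $f=0$ and $Sa(t)=0$ for $t\leq0$, that is, $a\in H(v)$. Thus $U^+<I$ on $N(v)$, and by time reversal $U^->-I$ on $N(v)$. By (G1), the function $g=\|U^+|_N\|$ is smaller than $1$ at every recurrent vector.

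Let $J$ be a Jacobi field with values in $N$, and put $\zeta=J'-U^+J$. Then $J'=U^+J+\zeta$ and $\zeta'=-U^+\zeta$. Writing $G(t)=\big|\int_0^tg(\varphi_sv)\,ds\big|$, we obtain
$$|\zeta(t)|\leq e^{G(t)}|\zeta(0)|,\qquad |J(t)|\leq e^{G(t)}\big(|J(0)|+|t|\,|\zeta(0)|\big).$$
By Birkhoff's theorem, $G(t)/|t|$ has a limit smaller than $1$ for $\mu$-almost every $v$. This bounds $D\varphi_t|_{E^c}$. The map is symplectic, so its inverse has the same norm.
\end{proof}

The proof also shows that $D\varphi_t|_{E^c}$ is bounded for $|t|\leq1$, uniformly in $v$. So Oseledets' theorem applies to it.

From now on $M$ has higher hyperbolic rank. Let $r=n-1-k$ be the rank of $N$ over $\cO$. If $r=0$ then $K\equiv-1$, so we assume $r>0$. We call $v\in\cO$ \emph{good} if it is recurrent, is Oseledets regular for $D\varphi_t|_{E^c}$, and satisfies the estimate of Lemma \ref{le:bunch}. Good vectors have full Liouville measure in $\cO$, so they are dense in $\cO$.

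\subsection{Transport of the center along the strong directions.}

Let $w$ be a smooth local section of $H$ over $\cO$. We regard it as a section of the pull-back of $TM$ to $SM$, with the pull-back connection $\nabla$. Define the $1$-forms
$$\theta_w^\pm(\xi)=\la w,\xi_1\pm\xi_2\ra.$$
The connection is torsion free and $\xi_2=\nabla_\xi v$, so
\begin{equation}\label{eq:dtheta}
d\theta^\pm_w(\xi,\eta)=\la\nabla_\xi w,\eta_1\pm\eta_2\ra-\la\nabla_\eta w,\xi_1\pm\xi_2\ra\pm\la R(\xi_1,\eta_1)v,w\ra.
\end{equation}
All the forms $\theta^\pm_w$ vanish on $E^c\oplus E^\mp$. Hence the restriction of $d\theta_w^\pm$ to this space depends only on the value of $w$ at the point, and it does so linearly.

Let $w^t$ be the section obtained from $w$ by parallel transport along orbits for time $t$. A Jacobi field satisfies $\la w,J\ra''=\la w,J\ra$. Therefore $\varphi_t^*\theta^\pm_{w^t}=e^{\pm t}\theta^\pm_w$, and
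\begin{equation}\label{eq:weight}
d\theta^\pm_{w(t)}(D\varphi_t\xi,D\varphi_t\eta)=e^{\pm t}\,d\theta^\pm_w(\xi,\eta),\qquad \xi,\eta\in E^c\oplus E^\mp.
\end{equation}

\begin{definition}
For $v\in\cO$ and $w\in H(v)$, the endomorphisms $P^\pm_w$ of $E^c(v)$ are given by
$$\omega(P_w^\pm\xi,\eta)=d\theta^\pm_w(\xi,\eta),\qquad\xi,\eta\in E^c(v).$$
\end{definition}

They are smooth on $\cO$, and \eqref{eq:weight} becomes
\begin{equation}\label{eq:P}
P^\pm_{w(t)}\circ D\varphi_t=e^{\pm t}\,D\varphi_t\circ P_w^\pm.
\end{equation}

\begin{remark}
Up to sign, $d\theta^\pm_w$ is the Lie derivative of $\omega$ along the strong vector field $(w,\mp w)$. Push $E^c$ by the flow of this field, and project back to $E^c$ along the strong and flow directions. Then $P^\pm_w$ measures the first order change of $\omega|_{E^c}$. This is the infinitesimal form of the corrected holonomy of \cite{Sa23}.
\end{remark}

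Define endomorphisms $A_w$ and $C_w$ of $N$ by requiring that, for $\xi\in E^c$, the $N$-component of $\nabla_\xi w$ be
$$(\nabla_\xi w)^N=C_w\xi_1+A_w\xi_2.$$
Again they depend linearly on the value of $w$ at the point. We drop the subscript when $w$ is fixed. Adding the two formulas \eqref{eq:dtheta} gives
\begin{equation}\label{eq:sum}
\tfrac12(P^++P^-)\xi=\big(A^*\xi_1,\ (C-C^*)\xi_1+A\xi_2\big).
\end{equation}

We will also need the relation
\begin{equation}\label{eq:CA}
A'=-C,
\end{equation}
where $w$ is parallel along the geodesic. To see it, extend $w$ so that it is parallel along the nearby orbits. Let $\xi=(0,a)$ with $a\in N$, and let $J$ be its Jacobi field. Then $(\nabla_{D\varphi_t\xi}w)'=R(\gamma_v',J)w$, which vanishes at $t=0$. The $N$-component of the left side at $t=0$ is $(CJ+AJ')'(0)=Ca+A'a$.

\section{Proofs}

Subsections \ref{ss:spheres}--\ref{ss:k2} use only the standing assumptions: $K\geq-1$, finite volume, no conjugate points, and higher hyperbolic rank.

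\subsection{$V$ is locally constant along great spheres.}\label{ss:spheres}

Let $v$ be good and let $w,\tilde w\in H(v)$. Consider the linear form
$$\ell_t=d\theta^+_{w(t)}\big((\tilde w(t),-\tilde w(t)),\,\cdot\,\big)\quad\hbox{on }E^c(\varphi_tv).$$
By \eqref{eq:weight}, $\ell_0=e^{-2t}\,\ell_t\circ D\varphi_t$. The forms $\ell_t$ stay bounded along a sequence $t_j\to+\infty$ with $\varphi_{t_j}v\to v$. So Lemma \ref{le:bunch} gives $\ell_0=0$. Evaluating $\ell_0$ on the vectors $(0,b)$, $b\in N$, by \eqref{eq:dtheta}, we find $(\nabla_{(\tilde w,-\tilde w)}w)^N=0$. The same argument with $\theta^-$ and $t_j\to-\infty$ gives $(\nabla_{(\tilde w,\tilde w)}w)^N=0$. Subtracting, and using continuity, we get
\begin{equation}\label{eq:vert}
(\nabla_{(0,\tilde w)}w)^N=0\quad\hbox{on }\cO.
\end{equation}

Fix $x\in M$, and consider the map $v\mapsto V(v)$ from $S_xM\cap\cO$ to the Grassmannian of $T_xM$. Its derivative in the direction $a\in v^\perp$ is a linear map $\psi_a:V\to N$. By \eqref{eq:vert}, $\psi_a=0$ for $a\in H$. For $a\in N$ we have $\psi_a(v)=a$ and $\psi_a(w)=A_wa$. So the map has constant rank $r$.

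Its fiber through $v$ is a $k$-dimensional submanifold of the unit sphere of $V(v)$, hence an open subset of that sphere. By the rank theorem, the image $\{\psi_a\}$ of the derivative is the same at all nearby points of the fiber.

For a unit vector $w\in H(v)$ put
$$v_s=\cos s\,v+\sin s\,w,\qquad w_s=-\sin s\,v+\cos s\,w.$$
For small $s$ we have just shown that $v_s\in\cO$ and $V(v_s)=V(v)$. We have also shown that $A_u(v_s)\psi_a(v_s)=\psi_a(u)$ for all $u\in H(v_s)$ and $a\in N$. In particular, with $A=A_w(v)$, and for $\tilde w\in H(v)$ orthogonal to $w$,
\begin{equation}\label{eq:rot}
\begin{aligned}
A_{w_s}(v_s)&=(\cos s\,A-\sin s\,I)(\cos s\,I+\sin s\,A)^{-1},\\
A_{\tilde w}(v_s)&=A_{\tilde w}(v)\,(\cos s\,I+\sin s\,A)^{-1}.
\end{aligned}
\end{equation}

\subsection{The eigenvalues of $A_w$ are $\pm i$.}\label{ss:eig}

By \eqref{eq:P}, $\tr P^\pm_{w(t)}=e^{\pm t}\tr P_w^\pm$. So these traces vanish at recurrent vectors, and hence on all of $\cO$. By \eqref{eq:sum}, $\tr A_w=0$ on $\cO$.

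Let $|w|=1$. The first line of \eqref{eq:rot} gives
$$\frac d{ds}\log\det(\cos s\,I+\sin s\,A)=\tr A_{w_s}(v_s)=0.$$
Thus $\det(I+\tau A)=(1+\tau^2)^{r/2}$ for small $\tau$. It follows that $r$ is even and that the eigenvalues of $A$ are $\pm i$. By \eqref{eq:sum}, $P^+_w+P^-_w$ is invertible at every point of $\cO$.

\subsection{The Green tensors are smooth on $\cO$.}\label{ss:smooth}

Let $v$ be good and let $w\in H(v)$ be a unit vector. By \eqref{eq:P} and Lemma \ref{le:bunch},
$$\|(P^+_w)^2\|\leq L^2e^{(2\rho-2)t}\,\|P^+_{w(t)}\|^2\qquad(t\geq0).$$
This is the step that uses bunching with $\theta=2$. Letting $t\to+\infty$ along return times, we get $(P_w^+)^2=0$. In the same way $(P_w^-)^2=0$. By continuity both identities hold on $\cO$.

Each of the two kernels therefore has dimension at least $r$ in the $2r$-dimensional space $E^c$. They meet trivially, because $P^+_w+P^-_w$ is invertible. So at every point of $\cO$
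$$E^c=\ker P^+_w\oplus\ker P_w^-,\qquad \ker P^\pm_w=\im P^\pm_w,\qquad\dim\ker P^\pm_w=r,$$
and the kernels are smooth subbundles.

At a good vector, $D\varphi_tP^+_w\xi=e^{-t}P^+_{w(t)}D\varphi_t\xi$ decays exponentially along the forward return times. So the nonzero vectors of $\im P_w^+$ have negative forward Lyapunov exponents. By (G2) they lie in the graph of $U^-|_N$. Counting dimensions, and arguing in the same way for $P^-_w$, we obtain
\begin{equation}\label{eq:ker}
\ker P^\pm_w=\{(a,U^\mp a):\ a\in N\}.
\end{equation}

These graphs have slope at most $1$, and good vectors are dense. So the smooth bundles $\ker P^\pm_w$ are graphs everywhere on $\cO$, and they do not depend on $w$. We redefine $U^\pm$ on a null subset of $\cO$ so that \eqref{eq:ker} holds on all of $\cO$. They are now smooth and symmetric there. The Riccati equation and the inequalities in (G1) and (G3) persist by continuity. In the Anosov case nothing is modified.

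\subsection{Algebraic relations.}\label{ss:alg}

Fix a unit vector $w\in H$, and consider the following operators on $N$:
$$\Delta=U^+-U^-,\qquad \Gamma=2I-\Delta,\qquad Z=U^++U^-,\qquad W=\tfrac12(A-A^*).$$
The two graphs \eqref{eq:ker} are transverse, so $\Delta>0$. The Riccati equations give
\begin{equation}\label{eq:ric}
\Delta'=-\tfrac12(Z\Delta+\Delta Z),\qquad Z'=2I-2S-\tfrac12Z^2-\tfrac12\Delta^2.
\end{equation}

By \eqref{eq:ker}, $d\theta^\pm_w\big((a,U^\mp a),(0,b)\big)=0$ for all $a,b\in N$. By \eqref{eq:dtheta} this means
$$C=\pm A^*-2WU^\mp.$$
Adding and subtracting these two equations, and recalling \eqref{eq:CA}, we find
\begin{equation}\label{eq:C}
A'=-C=WZ,\qquad A^*=-W\Delta,\qquad A=\Delta W.
\end{equation}
The last identity is the adjoint of the previous one. It shows that $W$ is invertible. Also $2W=A-A^*=\Delta W+W\Delta$, that is,
\begin{equation}\label{eq:sym}
\Delta W=W\Gamma,\qquad \Gamma W=W\Delta.
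\end{equation}
Hence \emph{$\Gamma$ and $\Delta$ have the same eigenvalues}, and in particular $\Gamma>0$.

The operator $A=\Delta W$ is conjugate to the skew operator $\Delta^{1/2}W\Delta^{1/2}$, so it is diagonalizable over $\mathbb C$. By Subsection \ref{ss:eig}, $A^2=-I$. Together with \eqref{eq:C} and \eqref{eq:sym} this yields
\begin{equation}\label{eq:alg}
\begin{gathered}
W^2=-(\Delta\Gamma)^{-1},\qquad AW=-\Gamma^{-1},\qquad AA^*=\Delta\Gamma^{-1},\\
A\Delta^{-1}A^*=\Delta\Gamma^{-2},\qquad A^*f(\Delta)A=\Gamma\Delta^{-1}f(\Gamma)
\end{gathered}
\end{equation}
for every polynomial $f$. In particular $A^*A=\Gamma\Delta^{-1}$.

Since $A^2=-I$, the first line of \eqref{eq:rot} reduces to $A_{w_s}(v_s)=A$. As $A^*A$ determines $\Delta$, we conclude that
\begin{equation}\label{eq:const}
A_{w_s}(v_s)=A_w(v),\qquad \Delta(v_s)=\Delta(v)\qquad\hbox{for small }s.
\end{equation}

\subsection{If $k\geq2$, then $\Delta=I$.}\label{ss:k2}

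Take orthonormal vectors $w,\tilde w\in H(v)$, and put $A=A_w(v)$ and $G=\Gamma\Delta^{-1}$. We have $A_u^*A_u=G$ for every unit vector $u\in H$, and $G(v_s)=G(v)$ by \eqref{eq:const}. Apply this with $u=\tilde w$ at $v_s$. The second line of \eqref{eq:rot} gives
$$(\cos s\,I-\sin s\,A)^*\,G\,(\cos s\,I-\sin s\,A)=G.$$
Differentiating at $s=0$, we get $A^*G+GA=0$. But $A^*=GA^{-1}=-GA$, so $GA(I-G)=0$. Hence $G=I$, and $\Delta=I$ on $\cO$.

\subsection{If $k=1$, then $\cO=SM$.}\label{ss:closed}

Here we assume that we are in case (1) or (2) of Theorem \ref{th:2}. Since $SM$ is connected, it is enough to show that $\cO$ is closed.

\begin{lemma}\label{le:deg}
Suppose that $v_j\in\cO$ converge to $v\notin\cO$. Then, along a subsequence, the smallest eigenvalue of $\Delta(v_j)$ tends to $0$.
\end{lemma}

\begin{proof}
Pass to a subsequence so that $N(v_j)$ converges. Since $\dim H(v)>k$, there are unit vectors $b_j\in N(v_j)$ converging to some $b\in H(v)$. We claim that $\la\Gamma(v_j)b_j,b_j\ra\to0$. This suffices, because $\Gamma$ and $\Delta$ have the same eigenvalues.

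In the Anosov case the claim follows from the continuity of $U^\pm$, since $U^\pm(v)b=\pm b$. If there are no focal points, then $0\leq Y\leq I$, so \eqref{eq:Y} gives $Y'\leq S-Y$. Therefore, for every $T>0$,
$$\la Y(v_j)b_j,b_j\ra\leq e^{-T}+\int_{-T}^0\la Sb_j(t),b_j(t)\ra\,dt.$$
The integral tends to $0$, because $b\in H(v)$. So $\la(I-U^+)b_j,b_j\ra\to0$. The same holds for $I+U^-$, and $\Gamma$ is the sum of these two operators.
\end{proof}

In the Anosov case, (G4) and Lemma \ref{le:deg} show that $\cO$ is closed. For the rest of this subsection $M$ has no focal points. We will bound $\Delta$ from below by a curvature inequality.

Let $v\in\cO$, and let $w\in H(v)$ be a unit vector. The set of $s$ for which $v_s\in\cO$ and $V(v_s)=V(v)$ is open. On its component through $0$, the operator $\Delta(v_s)$ is constant by \eqref{eq:const}. By Lemma \ref{le:deg} and the continuity of $V$ on $\cO$, this component is also closed. So the whole circle $\{v_s\}$ lies in $\cO$, and \eqref{eq:const} holds for all $s$. In particular $w=v_{\pi/2}$ lies in $\cO$, and
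$$H(w)=\R v,\qquad N(w)=N(v),\qquad A_{-v}(w)=A,\qquad \Delta(w)=\Delta(v).$$

\begin{lemma}\label{le:ineq}
On $N(v)$ we have $S_v+S_w\geq3(I-\Delta)$.
\end{lemma}

\begin{proof}
Operators without an argument are evaluated at $v$.

\emph{Step 1: $S_w=A^*S_vA$.} The function
$$Q(p,q)=\la R(p,q)q,p\ra+|p\wedge q|^2$$
is nonnegative on $T_xM\times T_xM$ and vanishes at $(v,w)$. For $a,b\in N$, the second order term of $Q(v+a,w+b)$ is a nonnegative quadratic form
$$\la S_wa,a\ra+2\Lambda(a,b)+\la S_vb,b\ra,$$
where $\Lambda$ is bilinear. Since $Q(\tilde v,w(\tilde v))=0$ for all $\tilde v\in S_xM$ near $v$, this form vanishes at $(a,Aa)$. So $(a,Aa)$ lies in its kernel. Pairing with $(a,0)$ and with $(0,Aa)$ gives
$$\la S_wa,a\ra=-\Lambda(a,Aa)=\la S_vAa,Aa\ra.$$

\emph{Step 2: $S_v+A^*S_vA=\frac32(\Gamma-Z\Gamma^{-1}Z)$.} Differentiate $A^2=-I$ along the geodesic. By \eqref{eq:C} and \eqref{eq:alg} we get $WZA=\Gamma^{-1}Z$. Since $W^{-1}\Gamma^{-1}=-W\Delta=A^*$, this says that
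\begin{equation}\label{eq:ZA}
ZA=A^*Z.
\end{equation}
Differentiating once more gives $Z'A-A^*Z'=-2ZWZ$. Multiply on the left by $A^*$, and use \eqref{eq:ZA} and $AW=-\Gamma^{-1}$. The result is
$$Z'+A^*Z'A=2Z\Gamma^{-1}Z.$$
Now substitute $Z'$ from \eqref{eq:ric}. By \eqref{eq:ZA} and \eqref{eq:alg},
$$Z^2+A^*Z^2A=Z(I+AA^*)Z=2Z\Gamma^{-1}Z,$$
and
$$(2I-\tfrac12\Delta^2)+A^*(2I-\tfrac12\Delta^2)A=\tfrac12\Gamma(2I+\Delta)+\tfrac12\Gamma(2I+\Gamma)=3\Gamma.$$
Thus $3\Gamma-2(S_v+A^*S_vA)-Z\Gamma^{-1}Z=2Z\Gamma^{-1}Z$, as claimed.

\emph{Step 3: $Z\Gamma^{-1}Z\leq\Delta$.} Choose local unit sections of $H$ near $v$ and near $w$, with values $w$ at $v$ and $-v$ at $w$. View them as maps of $SM$. Their composition is $\tilde v\mapsto-\tilde v$. The derivative of the first one sends $(a,0)$, $a\in N$, to $(a,Ca)$. Differentiating the composition gives $C(w)+AC=0$, where $C(w)=C_{-v}(w)$. The operator $W$ is the same at $v$ and at $w$, so by \eqref{eq:C} and \eqref{eq:alg}
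$$Z(w)=-W^{-1}C(w)=-W^{-1}AWZ=A^*Z=ZA.$$
By (G3), $-\Delta\leq Z\leq\Delta$ both at $v$ and at $w$. If $T$ is symmetric and $-\Delta\leq T\leq\Delta$, then $T\Delta^{-1}T\leq\Delta$. Taking $T=Z$ and $T=ZA=A^*Z$, we obtain
$$Z\Delta^{-1}Z\leq\Delta,\qquad Z\Delta\Gamma^{-2}Z=ZA\Delta^{-1}A^*Z\leq\Delta.$$
The positive operators $\Delta$ and $\Gamma$ commute, so $\Gamma^{-1}\leq\frac12(\Delta^{-1}+\Delta\Gamma^{-2})$. This proves the claim.

The three steps give $S_v+S_w\geq\frac32(\Gamma-\Delta)=3(I-\Delta)$.
\end{proof}

If $K\leq0$, then $S_v+S_w\leq2I$. So $\Delta\geq\frac13I$ on $\cO$, and $\cO$ is closed by Lemma \ref{le:deg}.

In general, suppose that $v_j\in\cO$ converge to $v\notin\cO$. After passing to a subsequence, there are unit vectors $w_j\in H(v_j)$ and $y_j\in N(v_j)$ with
$$w_j\to w,\qquad y_j\to y,\qquad \Delta(v_j)y_j=\lambda_jy_j,\qquad\lambda_j\to0.$$
Along $\gamma_{v_j}$, the function $f_j(t)=\la U^+y_j(t),y_j(t)\ra$ is nonnegative. It satisfies $f_j(0)\leq\lambda_j$ and $f_j'\leq-\la Ry_j,y_j\ra$. Therefore
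$$\int_0^\epsilon\la Ry_j(t),y_j(t)\ra\,dt\leq\lambda_j\qquad\hbox{for every }\epsilon>0.$$
Letting $j\to\infty$ and then $\epsilon\to0$, we get $\la R_vy,y\ra\leq0$. Since $\Delta(w_j)=\Delta(v_j)$, the same argument gives $\la R_wy,y\ra\leq0$. Hence $\la(S_v+S_w)y,y\ra\leq2$. By Lemma \ref{le:ineq} and continuity, this number is at least $3$. This contradiction shows that $\cO$ is closed.

\subsection{If $k=1$ and $\cO=SM$, then $\Delta=I$.}\label{ss:euler}

Write $r=2l$ with $l\geq1$, and fix $x\in M$. The sphere $S_xM\cong S^{2l+1}$ is simply connected, so the line field $H$ on it has a smooth unit section $w$. By Subsection \ref{ss:spheres}, the integral curves of $w$ are the great circles $s\mapsto v_s$. They define a free action of $\R/2\pi\mathbb Z$. Let $\Sigma$ be the quotient, a closed simply connected manifold of dimension $2l$.

The $1$-form $\kappa=\la w,\cdot\ra$ on $S_xM$ satisfies
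$$\kappa(w)=1,\qquad d\kappa(w,\cdot)=0,\qquad d\kappa(a,b)=2\la Wa,b\ra\quad(a,b\in N).$$
So $\kappa$ is a connection form, and $d\kappa/2\pi$ represents, up to sign, the Euler class $e$ of the bundle $S_xM\to\Sigma$. The total space is a sphere, so the Gysin sequence shows that $e^l$ generates $H^{2l}(\Sigma;\mathbb Z)$. Consequently
$$\Big|\int_{S_xM}\kappa\wedge(d\kappa)^l\Big|=(2\pi)^{l+1}=2^l\,l!\operatorname{vol}(S^{2l+1}).$$

The integrand equals $2^l\,l!\operatorname{Pf}(W)$ times the volume form. By \eqref{eq:alg},
$$|\operatorname{Pf}(W)|=\det(\Delta\Gamma)^{-1/4}.$$
In particular the Pfaffian never vanishes, so it has constant sign. Hence the mean value of $\det(\Delta\Gamma)^{-1/4}$ over $S_xM$ is $1$. But $0<\Delta\Gamma=I-(I-\Delta)^2\leq I$, so this function is at least $1$, with equality only where $\Delta=I$. Therefore $\Delta=I$ on $S_xM$.

\subsection{Proof of Theorems \ref{th:1} and \ref{th:2}}

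The number $r=n-1-k$ is even by Subsection \ref{ss:eig}, and $k\geq1$. So case (3) implies case (4). If $k\geq2$, then $\Delta=I$ on $\cO$ by Subsection \ref{ss:k2}. If $k=1$, we are in case (1) or (2), and the same conclusion follows from Subsections \ref{ss:closed} and \ref{ss:euler}.

The first equation in \eqref{eq:ric} now gives $Z=0$, and the second gives $S=\frac34I$ on $N$. So for $v\in\cO$,
$$R_v=-I\ \hbox{ on }H(v),\qquad R_v=-\tfrac14I\ \hbox{ on }N(v).$$
By continuity, the eigenvalue $-1$ of $R_v$ has multiplicity exactly $k$ on the closure of $\cO$. Hence $\cO$ is closed, and $\cO=SM$.

Since $H$ and $N$ are parallel along geodesics, $(\nabla_vR)(\cdot,v)v=0$ for every $v\in SM$. This identity implies $\nabla R=0$ (see \cite[Chapter 2]{Be78}). So $M$ is locally symmetric, with $-1\leq K\leq-\frac14$. This proves Theorem \ref{th:2}. Theorem \ref{th:1} follows from case (1) and (G3). \qed

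\subsection{Proof of Corollary \ref{cor}}

If $H(v)=0$, then $T_vSM$ is the sum of $E^c(v)$ and the flow direction. By Lemma \ref{le:bunch}, all Lyapunov exponents are smaller than $1$ at $\mu$-almost every such $v$. So the hypothesis gives $H(v)\neq0$ for $\mu$-almost every $v$. These vectors are dense, and $\dim H$ is upper semicontinuous, so $H(v)\neq0$ for all $v$. For $0\neq w\in H(v)$, the field $e^tw(t)$ is a Jacobi field making curvature $-1$ with $\gamma_v$. Thus $M$ has higher hyperbolic rank, and Theorem \ref{th:1} applies. \qed

\begin{thebibliography}{CNS22}

\bibitem[Ba85]{Ba85} W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. 122 (1985).

\bibitem[Be78]{Be78} A. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[BFL92]{BFL92} Y. Benoist, P. Foulon, F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

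\bibitem[BS87]{BS87} K. Burns, R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES 65 (1987).

\bibitem[CNS20]{CNS20} C. Connell, T. Nguyen, R. Spatzier, \emph{Hyperbolic rank rigidity for manifolds of $\frac14$-pinched negative curvature}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[CNS22]{CNS22} C. Connell, T. Nguyen, R. Spatzier, \emph{Carnot metrics, dynamics and local rigidity}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[Co08]{Co08} D. Constantine, \emph{2-frame flow dynamics and hyperbolic rank-rigidity in nonpositive curvature}, J. Mod. Dyn. 2 (2008).

\bibitem[Eb73]{Eb73} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973).

\bibitem[Es77]{Es77} J.-H. Eschenburg, \emph{Horospheres and the stable part of the geodesic flow}, Math. Z. 153 (1977).

\bibitem[GG01]{GG01} H. Gluck, W. Gu, \emph{Volume-preserving great circle flows on the 3-sphere}, Geom. Dedicata 88 (2001).

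\bibitem[Ha91]{Ha91} U. Hamenst\"adt, \emph{A geometric characterization of negatively curved locally symmetric spaces}, J. Differential Geom. 34 (1991).

\bibitem[Ka88]{Ka88} M. Kanai, \emph{Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations}, Ergodic Theory Dynam. Systems 8 (1988).

\bibitem[Kl74]{Kl74} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974).

\bibitem[Li18]{Li18} S. Lin, \emph{Curvature free rigidity for higher rank three-manifolds}, Indiana Univ. Math. J. 67 (2018).

\bibitem[Sa23]{Sa23} R. Saghin, \emph{On invariant holonomies between centers}, arXiv preprint, 2023.

\bibitem[SSS16]{SSS16} B. Schmidt, K. Shankar, R. Spatzier, \emph{Positively curved manifolds with large spherical rank}, Comment. Math. Helv. 91 (2016).

\bibitem[SSW05]{SSW05} K. Shankar, R. Spatzier, B. Wilking, \emph{Spherical rank rigidity and Blaschke manifolds}, Duke Math. J. 128 (2005).

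\end{thebibliography}

\end{document}
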